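\documentclass{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\Ga}{\Gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}
\newcommand{\x}{\times}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Fillability of tight contact circle bundles and Seifert fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which tight contact structures on oriented circle bundles
over closed, oriented surfaces of positive genus are weakly
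symplectically fillable, and we extend the answer to Seifert
fibrations over such surfaces. This answers a question of
Niederkr\"uger and Wendl and proves a conjecture of Lisca and
Stipsicz. The fillings are built from translation structures on the
base, and the obstruction comes from a symplectic cut.
\end{abstract}

\keywords{Tight contact structures, weak fillings, circle bundles, Seifert fibrations}

\maketitle

\section{Introduction}\label{s:intro}

Contact structures on oriented three--manifolds will be coorientable
and, unless we say otherwise, positive. A \emph{filling} of a closed
contact three--manifold $(Y,\xi)$ is a compact symplectic
four--manifold $(W,\om)$ with oriented boundary $Y$ such that
$\om|_\xi$ is nowhere zero. Thus fillings are always meant in the weak
sense. A union of components of a fillable contact manifold is called
\emph{semi--fillable}. Since boundary components can be capped
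off~\cite{El2, Et1}, semi--fillable structures are in fact fillable.
They are also tight~\cite{El1}, and the first tight structures without
fillings were found by Etnyre and Honda~\cite{EH}.

Let $\pi\colon Y_{g,n}\to\Si_g$ be the oriented circle bundle with
Euler number $n$ over the closed, oriented surface of genus $g\geq 1$.
Its tight contact structures were classified by Giroux~\cite{Gi2} and
Honda~\cite{H2}. For $n\geq 2g$, Honda's list contains virtually
overtwisted structures $\xi_0$ and $\xi_1$. Lisca and
Stipsicz~\cite{LS1} proved that these are not semi--fillable when
\[
d(d+1)\leq 2g\leq n\leq (d+1)^2+3
\]
for some positive integer $d$, and in~\cite{LS2} they reached the
whole range $n\geq 2g$. Here we decide fillability for every tight
contact structure on every $Y_{g,n}$.

By a \emph{dividing multicurve} we mean a nonempty subset
$\Ga\subset\Si_g$ which is the regular zero set of a smooth function.
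The components of $\Si_g\setminus\Ga$ are its \emph{regions}. By work
of Lutz~\cite{Lu}, $Y_{g,n}$ carries an $S^1$--invariant contact
structure $\xi_\Ga$, unique up to isotopy, which is tangent to the
fibers exactly over $\Ga$. We call $\Ga$ \emph{admissible} if each
region contains a simple closed curve which does not separate $\Si_g$.

\begin{thm}\label{t:main}
Let $g\geq 1$ and $n\in\Z$. The contact structure $\xi_\Ga$ on
$Y_{g,n}$ is fillable if $\Ga$ is admissible, and it is not
semi--fillable otherwise. Every tight contact structure on $Y_{g,n}$
which is not isotopic to some $\xi_\Ga$ is fillable.
\end{thm}

In particular, the answer does not depend on $n$. For example, if
$\Ga$ is one curve splitting $\Si_g$ into pieces of genus $h$ and
$g-h$, then $\xi_\Ga$ is fillable exactly when $0<h<g$. If $\Ga$
consists of two parallel separating curves, then $\xi_\Ga$ is never
fillable. Honda's structures correspond to multicurves having a disk
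among their regions (Remark~\ref{r:honda}), so the theorems
of~\cite{LS1, LS2} are special cases of Theorem~\ref{t:main}.

\begin{rem}
Besides~\cite{LS1, LS2}, the closest earlier work is that of
Niederkr\"uger and Wendl. They proved that $\xi_\Ga$ is fillable when
no component of $\Ga$ separates \cite[Theorem~5]{NW}; for $g=1$
see~\cite{DG1}. They also proved the negative part of
Theorem~\ref{t:main} for $n=0$ and $\Ga$ without contractible or
parallel components \cite[Corollary~4]{NW}, as an instance of their
planar torsion obstruction. Their Question~1 asks what happens on
$Y_{g,0}$ when there is a planar region and $\Ga$ has both separating
and nonseparating components. Theorem~\ref{t:main} answers this
question. The last sentence of the theorem is essentially contained
in~\cite{Gi2, H2}. Finally, \emph{strong} fillability of $\xi_\Ga$ was
settled by Lisi, Van Horn-Morris and Wendl~\cite{LVW1, LVW2}: it holds
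exactly when $n\geq 0$ and there are just two regions, diffeomorphic
to each other. We shall not use that result.
\end{rem}

A filling which is exact on its boundary can be deformed to a strong
one~\cite{El2}. Our second result says which other cohomology classes
occur.

\begin{thm}\label{t:classes}
Let $c\in H^2(Y_{g,n};\R)$ be nonzero. Then $(Y_{g,n},\xi_\Ga)$ has a
filling $(W,\om)$ with $[\om|_{\del W}]=c$ if and only if the
restriction of $c$ to $\pi^{-1}(R)$ is nonzero for every region $R$.
\end{thm}

The criterion of Theorem~\ref{t:main} survives the introduction of
singular fibers. The \emph{twisting number} $t(\xi)$ of a contact
structure on a Seifert fibered manifold is the supremum, over
Legendrian curves isotopic to a regular fiber, of the contact framing
measured against the framing given by the fibration.

\begin{thm}\label{t:seifert}
Let $M$ be a closed, oriented Seifert fibered three--manifold with base
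$\Si_g$, $g\geq 1$, and let $\xi$ be a tight contact structure on $M$.
\begin{enumerate}
\item[(a)] If $t(\xi)<0$, then $\xi$ is fillable.
\item[(b)] If $t(\xi)\geq 0$, then $(M,\xi)$ is obtained from some
$(Y_{g,n},\xi_\Ga)$ by negative contact surgeries along finitely many
fibers over points of $\Ga$. A contact manifold obtained in this way
is fillable if and only if $\Ga$ is admissible.
\end{enumerate}
\end{thm}

Part~(a) is a short deduction from the work of Massot~\cite{Ma}, which
already covers many cases; compare also~\cite{Gh}, and~\cite{CM} for
genus zero. The new point is the criterion in~(b). To state a
consequence, view $Y_{g,2g-2}$ as the unit cotangent bundle of
$\Si_g$, and let $\zeta$ be its canonical contact structure, for which
all fibers are Legendrian.

\begin{cor}\label{c:conj}
Let $g\geq 1$, $\frac12\leq r_1<1$ and $r_2,\ldots,r_k<0$, with all
$r_i$ rational. No contact manifold obtained from $(Y_{g,2g-2},\zeta)$
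by contact surgeries with coefficients $r_1,\ldots,r_k$ along distinct
fibers is fillable.
\end{cor}

Lisca and Stipsicz introduced these structures by a surgery diagram
in~\cite{LS3}. They showed that all of them are tight, proved
nonfillability in some cases with $k=1$, and conjectured it in general
\cite[Conjecture~2]{LS3}.

To construct fillings we find a closed two--form on $Y_{g,n}$ which is
nondegenerate both on $\xi_\Ga$ and on a negative contact structure.
As in the argument of Eliashberg and Thurston for taut
foliations~\cite{ET}, this makes $[0,1]\x Y_{g,n}$ a semi--filling.
The two--form comes from a translation structure on $\Si_g$ in which
each component of $\Ga$ is a closed geodesic or a pair of slits.

For the obstruction we enlarge a filling and collapse the fibers over
one region. This is a version of the spine removal of~\cite{LVW1},
which in turn extends constructions in~\cite{El2, We}; we carry it out
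by means of Lerman's cuts~\cite{Le1, Le2}. The new boundary consists
of connected sums of copies of $S^1\x S^2$, whose fillings are known.
A related use of symplectic disks to obstruct fillings appears
in~\cite{CET}.

Section~\ref{s:prelim} fixes notation and lists the facts on fillings
that we quote. The fillings are constructed in
Section~\ref{s:construction}. Section~\ref{s:cut} contains the
obstruction and the proof of Theorem~\ref{t:classes}, and the
remaining statements are proved in Section~\ref{s:seifert}.

\section{Invariant contact structures and fillings}\label{s:prelim}

\subsection*{Invariant forms}

Write $Y=Y_{g,n}$ and $\Si=\Si_g$. Forms on $\Si$ are identified with
their pull--backs to $Y$. Fix a connection form $\theta$, with
curvature $d\theta=F$, and a positive area form $\nu$ on $\Si$. Then
$\theta\wedge\nu$ orients $Y$. An invariant one--form can be written
as $\al=f\theta+\la$ with $f\in C^\infty(\Si)$ and $\la\in\Om^1(\Si)$,
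and
\begin{equation}\label{e:contact}
\al\wedge d\al=\theta\wedge D(f,\la),\qquad
D(f,\la)=f^2F+f\,d\la+\la\wedge df.
\end{equation}
If $\al$ defines $\xi_\Ga$, then $\Ga=\{f=0\}$ and $\la\wedge df>0$
along $\Ga$. We put $\Si_\pm=\{\pm f>0\}$.

If $\be$ is a closed one--form and $\sigma$ is any two--form on $\Si$,
then $\Om=\be\wedge\theta+\sigma$ is closed, and
\begin{equation}\label{e:dominate}
\al\wedge\Om=\theta\wedge(f\sigma+\la\wedge\be).
\end{equation}
Integration along the fibers gives a surjection
$\pi_*\colon H^2(Y;\R)\to H^1(\Si;\R)$ with $\pi_*[\Om]=[\be]$, whose
kernel is $\pi^*H^2(\Si;\R)$. Over a region $R$ the corresponding map
is an isomorphism. Hence
\begin{equation}\label{e:restrict}
c|_{\pi^{-1}(R)}\neq 0\quad\Longleftrightarrow\quad(\pi_*c)|_R\neq 0.
\end{equation}

\begin{lem}\label{l:admissible}
If $\Ga$ is admissible, then some class in $H^2(Y;\R)$ is nonzero over
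every region. If it is not, then there is a planar region $R$ all of
whose boundary curves separate $\Si$, and every class in $H^2(Y;\R)$
vanishes over $R$.
\end{lem}

\begin{proof}
The group $H_1(R;\R)$ is spanned by simple closed curves, and such a
curve separates $\Si$ exactly when it is null--homologous in $\Si$. So
$R$ contains a nonseparating curve if and only if the restriction map
$H^1(\Si;\R)\to H^1(R;\R)$ is nonzero. Since $H^1(\Si;\R)$ is not a
finite union of proper subspaces, the assertions about classes follow
from~\eqref{e:restrict}. Finally, a region which has positive genus or
a nonseparating boundary curve contains a nonseparating curve.
\end{proof}

\subsection*{Known facts about fillings}

We shall use the following results.
\begin{enumerate}
\item[(F1)] Any boundary component of a filling can be capped off
symplectically, without changing the given symplectic
form~\cite{El2}; see also~\cite{Et1}.
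\item[(F2)] Legendrian surgery preserves fillability~\cite{EH, DG1}.
\item[(F3)] Let $W$ be a connected filling having a boundary component
diffeomorphic to $\#^k(S^1\x S^2)$, $k\geq 0$. Then $\del W$ is
connected, and $W$ is diffeomorphic to a blow--up of
$\natural^k(S^1\x D^3)$. In particular, the intersection form on
$H_2(W;\R)$ is negative definite and $\pi_1(\del W)\to\pi_1(W)$ is an
isomorphism.
\item[(F4)] If an open book with disconnected binding supports a
fillable contact structure, then so does the open book obtained by
capping one boundary component of the page with a disk
\cite[Theorem~5]{We}.
\end{enumerate}
Statement (F3) combines several theorems. The manifold
$\#^k(S^1\x S^2)$ has only one tight contact structure, and that
structure is planar. Therefore $\del W$ is connected by
\cite[Theorem~4.1]{Et2}, and $W$ is a blow--up of a Stein filling up
to deformation by \cite[Theorem~2]{NW}. The Stein filling is
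$\natural^k(S^1\x D^3)$ by Eliashberg's theorem~\cite{El1},
\cite[Chapter~16]{CE}.

\section{Construction of the fillings}\label{s:construction}

In this section we fill $\xi_\Ga$ in every cohomology class which is
nonzero over each region. We first work on the base, and then pass to
the circle bundle.

\subsection*{Closed one--forms on the base}

\begin{lem}\label{l:flat}
Suppose that $b\in H^1(\Si;\R)$ is nonzero on every region. Then there
are closed one--forms $\eta,\be$ on $\Si$ and a finite set
$Z\subset\Si$ such that:
\begin{enumerate}
\item $[\be]=b$;
\item $\be$ vanishes on $Z$, and $\eta\wedge\be>0$ on $\Si\setminus Z$;
\item at each point of $\Ga$ where $\be|_{T\Ga}=0$, the form $\be$ is
positive on vectors pointing into $\Si_+$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Ga_0$ be the union of the components of $\Ga$ on which $b$
vanishes, and let $\Ga_1=\Ga\setminus\Ga_0$. Cut $\Si$ along $\Ga_0$
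and collapse each boundary circle to a point. We get a closed,
possibly disconnected surface $\Si'$ containing $\Ga_1$ and a finite
set $P$. The set $P$ has two points $p^\pm_\gamma$ for each component
$\gamma$ of $\Ga_0$, where $p_\gamma^\pm$ lies on the side of
$\Si_\pm$. Choose a lift of $b$ to a class
\[
b'\in H^1(\Si,\Ga_0;\R)=H^1(\Si',P;\R).
\]

\emph{Step 1: forms on $\Si'$.} Identify each component $Q$ of
$\Si'\setminus\Ga_1$ with a closed Riemann surface minus finitely many
punctures. The values of $b'$ on small loops around the punctures are
nonzero and add up to zero. So there is a meromorphic differential
$\phi_Q$ whose poles are simple, lie at the punctures, and have these
values divided by $2\pi$ as residues. The class $b'|_Q-[\im\phi_Q]$
extends to the closed surface, where it is represented by the
imaginary part of a holomorphic differential. Adding that differential
to $\phi_Q$ we obtain
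\[
[\im\phi_Q]=b'|_Q\neq 0\quad\text{in } H^1(Q;\R).
\]
In particular, $\phi_Q$ has finitely many zeros.

Near a puncture, $\phi_Q=a\,dz/z$ in a suitable coordinate, with $a$
real. Thus the end is a flat cylinder on which $\phi_Q=dx+i\,dy$, and
the circles $x=\text{const}$ have length $2\pi|a|$. The two ends which
belong to one component of $\Ga_1$ have opposite residues. We may
therefore truncate them and glue them by a translation. The real and
imaginary parts of the $\phi_Q$ then give closed forms $\eta,\be$ on
$\Si'$ satisfying~(2), and $\be|_{T\Ga_1}$ is nowhere zero.

By the Mayer--Vietoris sequence, $[\be]$ differs from the image of
$b'$ in $H^1(\Si';\R)$ by a combination of the Poincar\'e duals of the
components of $\Ga_1$. We remove the difference by adding to $\be$
forms $k(x)\,dx$ supported in the cylinders. This changes neither
$\eta\wedge\be$ nor $\be|_{T\Ga_1}$.

\emph{Step 2: relative periods.} There is now a function
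$e\colon P\to\R$ such that
\[
\int_a\be=b'(a)+e(\del a)
\]
for all relative cycles $a$ in $(\Si',P)$. Since $\be$ has a nonzero
period on each $Q$, its primitive on the universal cover of $Q$ takes
every real value. The primitive has no local extrema, so each of its
level sets contains an arc of regular points. Hence we can choose, for
each $p\in P$, a path $a_p$ in $\Si'\setminus\Ga_1$ starting at $p$
with $\int_{a_p}\be=-e(p)$, in such a way that the endpoints are
distinct and are not zeros of $\be$. After a small perturbation the
paths define a motion of distinct points, which extends to an isotopy
supported away from $\Ga_1$. Pull back $\eta$ and $\be$ by its
time--one map. Then $\eta\wedge\be>0$ at $P$, and
\begin{equation}\label{e:periods}
\int_a\be=b'(a)\qquad\text{for all } a\in H_1(\Si',P;\R).
\end{equation}

\emph{Step 3: slits.} We now use the classical slit construction for
translation surfaces. Around each point of $P$ take centered
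coordinates with $\eta=dx$ and $\be=dy$, and cut along the short
segment $\{x=0,\ |y|\leq\ep\}$. For each $\gamma\subset\Ga_0$, glue
the left lip of the slit at $p^\pm_\gamma$ to the right lip of the
slit at $p^\mp_\gamma$, preserving $y$. This recovers $\Si$, with
$\gamma$ the union of the two glued segments.

At the lower end of the slits, a smooth chart $w=u+iv$ is defined by
$x+i(y+\ep)=iw^2$. At the upper end we use $x+i(y-\ep)=-iw^2$. In both
charts $\gamma=\{v=0\}$, and we choose the sign of $w$ so that
$\Si_+=\{v>0\}$. The forms $\eta$ and $\be$ are smooth on $\Si$, and
(2) holds once the ends of the slits are added to $Z$. Any loop in
$\Si$ can be deformed so that it crosses the slits only at their
midpoints. Hence (1) follows from~\eqref{e:periods}.

The restriction of $\be$ to $T\Ga$ vanishes only at the ends of the
slits. There
\[
\be=\pm d(u^2-v^2),
\]
with the positive sign at the lower end. Let $\chi$ be a cut--off
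function with small support, equal to $1$ near $0$. In each of these
charts replace $\gamma$ by the graph $v=\mp\delta\chi(u)$. For small
$\delta>0$, the only critical point of $u^2-\delta^2\chi(u)^2$ is
$u=0$. At the corresponding point of the graph we have
$\be=2\delta\,dv$, for either sign. So (3) holds for a multicurve
isotopic to $\Ga$, and we finish by pulling back the forms under an
ambient isotopy.
\end{proof}

\subsection*{Two contact structures of opposite signs}

Fix a class $c\in H^2(Y;\R)$ which is nonzero over every region. By
\eqref{e:restrict}, Lemma~\ref{l:flat} applies to $b=\pi_*c$. Let
$\eta$, $\be$ and $Z$ be as in that lemma.

\begin{lem}\label{l:positive}
There are a contact form $\al_+$ for $\xi_\Ga$ and a two--form
$\Om=\be\wedge\theta+\sigma$ such that $[\Om]=c$ and
$\al_+\wedge\Om>0$.
\end{lem}

\begin{proof}
Let $f\theta+\la$ be an invariant contact form for $\xi_\Ga$, and
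define a function $k$ by $df\wedge\be=k\nu$. At the zeros of $k$ on
$\Ga$, condition~(3) says that $\be$ is a positive multiple of $df$,
so $\la\wedge\be>0$ there. Hence, for a large constant $A$,
\[
\la\wedge\be+Ak^2\nu>0\quad\text{along }\Ga.
\]
Take a cut--off function $\chi$ supported in $[-1,1]$ with
$\chi(0)=1$, and set
\[
\la_+=\la+Ak\,\chi(f/\ep)\,df.
\]
Then $\la_+\wedge\be>0$ along $\Ga$. Moreover,
\[
D(f,\la_+)-D(f,\la)=Af\chi(f/\ep)\,dk\wedge df
\]
tends uniformly to zero with $\ep$. For small $\ep$, therefore,
$\al_+=f\theta+\la_+$ is an invariant contact form with multicurve
$\Ga$.

Put $\sigma=Bf\nu$. By~\eqref{e:dominate},
\[
\al_+\wedge\Om=\theta\wedge(Bf^2\nu+\la_+\wedge\be),
\]
which is positive for large $B$. Positivity is preserved if we add to
$\sigma$ a nonnegative form supported in $\Si_+$ or a nonpositive form
supported in $\Si_-$. Since $c-[\Om]\in\pi^*H^2(\Si;\R)$, we can
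arrange in this way that $[\Om]=c$.
\end{proof}

\begin{lem}\label{l:negative}
With $\Om$ as in Lemma~\ref{l:positive}, there is a one--form $\al_-$
on $Y$ such that $\al_-\wedge d\al_-<0$ and $\al_-\wedge\Om>0$.
\end{lem}

\begin{proof}
Since $\Om$ is nowhere zero, $\sigma$ does not vanish at any point of
$Z$. We claim that there is a map $\varphi\colon\Si\to\R/2\pi\Z$ with
\begin{equation}\label{e:phase}
d\varphi\wedge\be>0\ \text{ on }\Si\setminus Z,\qquad
\cos\varphi=\operatorname{sign}(\sigma/\nu)\ \text{ on } Z.
\end{equation}
Choose closed forms $\eta_1,\ldots,\eta_l$ which vanish near $Z$ and
represent a basis of $H^1(\Si,Z;\Z)$. For each $N>0$ there are
$a_j\in[0,2\pi]$ such that all periods of $N\eta+\sum a_j\eta_j$
relative to $Z$ lie in $2\pi\Z$. This form is then the differential of
a map $\varphi_1\colon\Si\to\R/2\pi\Z$ which vanishes on $Z$. Let
$\varphi_0$ be a real function, independent of $N$, which near each
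point of $Z$ equals $0$ or $\pi$ according as $\sigma$ is positive or
negative there. Put $\varphi=\varphi_0+\varphi_1$. The form
$d\varphi-N\eta$ vanishes on a fixed neighborhood of $Z$ and is
bounded independently of $N$. So~\eqref{e:phase} holds for large $N$.

At a point of $Z$ we have $D(\cos\varphi,\la_0)=F\pm d\la_0$ for any
one--form $\la_0$ on $\Si$. Choose $\la_0$ so that this is negative at
all points of $Z$, and define
\[
\al_-=\cos\varphi\,\theta+\la_0+K(d\varphi-\sin\varphi\,\be).
\]
Equations~\eqref{e:contact} and~\eqref{e:dominate} give
\begin{align*}
\al_-\wedge d\al_-&=\theta\wedge
\bigl(D(\cos\varphi,\la_0)-K\,d\varphi\wedge\be\bigr),\\
\al_-\wedge\Om&=\theta\wedge
\bigl(\cos\varphi\,\sigma+\la_0\wedge\be+K\,d\varphi\wedge\be\bigr).
\end{align*}
Over a fixed neighborhood of $Z$ both expressions have the required
signs for all $K\geq 0$. Over its compact complement they have the
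required signs for large $K$, by~\eqref{e:phase}.
\end{proof}

\begin{prop}\label{p:exist}
If $c\in H^2(Y;\R)$ is nonzero over every region, then $(Y,\xi_\Ga)$
has a filling $(W,\om)$ with $[\om|_{\del W}]=c$.
\end{prop}

\begin{proof}
Consider $\om=\Om+d(t\al_+)$ on $[-\ep,0]\x Y$. Along $t=0$ its square
is $2\,dt\wedge\al_+\wedge\Om>0$. For small $\ep$ it is therefore
symplectic, and its restriction to $t=-\ep$ is nowhere zero on
$\ker\al_-$. That boundary component is $-Y$, on which $\ker\al_-$ is
a positive contact structure. We cap it off using~(F1).
\end{proof}

\section{Symplectic cuts and the proof of Theorem~\ref{t:classes}}
\label{s:cut}

We now study fillings which are exact over some region. The first
lemma is standard (compare~\cite{El2, MNW}), and its proof is short
enough to recall.

\begin{lem}\label{l:collar}
Let $(W,\om)$ be a filling of $(Y,\ker\al)$ with
$\al\wedge\om|_Y>0$, and let $\Om$ be a closed two--form cohomologous
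to $\om|_Y$. Then $\om$ extends to a symplectic form on
$\widehat W=W\cup([0,\infty)\x Y)$ which equals $\Om+d(t\al)$ for all
$t$ larger than some $T>0$.
\end{lem}

\begin{proof}
In a suitable collar $(-\ep,0]\x Y$ we have $\om=\om|_Y+d(t\al)$.
Write $\Om=\om|_Y+d\mu$, and extend $\om$ by
$\om|_Y+d(t\al+\kappa(t)\mu)$, where $\kappa$ rises from $0$ to $1$.
The square of this form is
\[
2\,dt\wedge(\al+\kappa'\mu)\wedge(\om|_Y+\kappa\,d\mu+t\,d\al).
\]
It is positive for all $t\geq 0$, provided that $\kappa'$ is small and
$\kappa$ vanishes until $t$ is large.
\end{proof}

\begin{prop}\label{p:cut}
Let $(W,\om)$ be a filling of $(Y,\xi_\Ga)$, and suppose that $\om$ is
exact on $\pi^{-1}(R)$ for some region $R$. Then:
\begin{enumerate}
\item[(a)] $\Si\setminus R$ is connected;
\item[(b)] $\om$ is exact on $Y$;
\item[(c)] $R$ is not a disk.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $W$ is connected. Choose an invariant contact form
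$\al=f\theta+\la$ with $\al\wedge\om|_Y>0$. Reversing the orientations
of both the base and the fibers if necessary, we may assume that $f>0$
on $R$. Let $N$ be a collar enlargement of $\overline R$. We take the
connection $\theta$ flat over $N$, and we apply Lemma~\ref{l:collar}
with a form $\Om$ which vanishes over $N$.

On $(T,\infty)\x\pi^{-1}(R)$ the symplectic form is $d(t\al)$, and the
circle action is free and Hamiltonian with moment map $H=tf$. Fix
$h>T\max f$. The level set $\{H=h\}$ is the graph $t=h/f$ over
$\pi^{-1}(R)$, and it is closed in $\widehat W$. Delete $\{H>h\}$ and
collapse the orbits in $\{H=h\}$. This is a symplectic
cut~\cite{Le1}, so the result $\widehat W'$ is a symplectic manifold.
It contains $W$, and the collapsed level set is a copy of $R$.

For small $\delta>0$, let $W'\subset\widehat W'$ be the compact,
connected domain obtained by discarding $\{t>h/\delta\}$. Set
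\[
S=R\cap\{f\geq\delta\},\qquad C=\Si\setminus\operatorname{int}S.
\]
Then $S\cong\overline R$ and $C\cong\Si\setminus R$. The boundary
$Y'=\del W'$ is obtained from $\pi^{-1}(C)$ by collapsing the fibers
over $\del C$. The resulting circles bound a copy of $S$ in $W'$.

We check that $W'$ is a filling. For small $\delta$, the invariant
form $\al_\delta=\al-\delta\theta$ is contact and satisfies
\begin{equation}\label{e:cutdom}
\al_\delta\wedge\bigl(\Om+\tfrac h\delta\,d\al\bigr)>0.
\end{equation}
Its contact moment map is $f-\delta$, which vanishes transversely over
$\del C$. Thus $Y'$ is a contact cut, and $\al_\delta$ descends to a
contact form $\al'$ on $Y'$~\cite{Le2}. Away from the collapsed
circles, the symplectic form is positive on $\ker\al'$
by~\eqref{e:cutdom}. Near those circles $\Om$ and $d\theta$ vanish, so
the symplectic form restricts to $(h/\delta)\,d\al'$. By continuity
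this also holds on the circles themselves. Hence $W'$ is a filling of
$(Y',\ker\al')$.

The bundle is trivial over $C$, so $Y'\cong\del(C\x D^2)$. Thus each
component of $C$ contributes one component of $Y'$, diffeomorphic to
some $\#^k(S^1\x S^2)$. By~(F3), $Y'$ is connected, which proves~(a).

A class in $H_2(Y;\R)$ has square zero in $W'$, because $Y=\del W$ is
a two--sided hypersurface. By~(F3) it vanishes in $H_2(W';\R)$, so
$\om$ evaluates trivially on it. This proves~(b).

Finally, suppose that $R$ is a disk. Then the collapsed circle is
null--homotopic in $W'$, and hence in $Y'$ by~(F3). Projecting $Y'$ to
$C$, we find that $\del C$ is null--homotopic in $C$. This is
impossible, because $C$ has genus $g\geq 1$.
\end{proof}

\begin{prop}\label{p:criterion}
The contact structure $\xi_\Ga$ on $Y_{g,n}$ is fillable if and only
if $\Ga$ is admissible.
\end{prop}

\begin{proof}
If $\Ga$ is admissible, apply Lemma~\ref{l:admissible} and
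Proposition~\ref{p:exist}. Otherwise, let $R$ be the planar region
given by Lemma~\ref{l:admissible}. Any filling would be exact over
$R$, so $\Si\setminus R$ would be connected by
Proposition~\ref{p:cut}(a). Since the boundary curves of $R$ separate
$\Si$, there could then be only one of them. So $R$ would be a disk,
contrary to Proposition~\ref{p:cut}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:classes}]
The condition is sufficient by Proposition~\ref{p:exist} and necessary
by Proposition~\ref{p:cut}(b).
\end{proof}

\section{Contact surgery and the proofs of Theorems~\ref{t:main}
and~\ref{t:seifert}}\label{s:seifert}

Throughout this section, $M$ is a Seifert fibered manifold as in
Theorem~\ref{t:seifert}. We use convex surface theory as presented
in~\cite{H1}, and we adjust characteristic foliations on convex tori
by Giroux's flexibility theorem without further comment.

\subsection*{Solid tori}

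On the boundary of a fibered solid torus, choose a section $\mu_0$ so
that $\mu_0$ and the regular fiber $\phi$ form a positive basis of
homology. We say that $q\mu_0-x\phi$ has \emph{slope} $x/q$. Thus the
fibers have slope $\infty$, and the core is a regular fiber exactly
when the meridian has integral slope. Intervals of slopes are taken in
the increasing cyclic order of $\R\cup\{\infty\}$. A convex torus with
two dividing curves of reduced slope $x/q$, $q\geq 0$, can be
perturbed to contain a Legendrian fiber of twisting $-q$. We need
three standard facts.

\begin{enumerate}
\item[(T1)] Consider a tight solid torus with convex boundary,
meridional slope $r$ and boundary slope $s$. Then $r\neq s$, and each
rational slope in $(r,s]$ is realized by a boundary--parallel convex
torus with two dividing curves. In a tight $T^2\x[0,1]$ with convex
boundary, each of the two boundary slopes is also realized by such a
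torus~\cite{Gi1, H1}.

\item[(T2)] If the slopes $r'$ and $s$ have intersection number one,
there is a unique tight solid torus with meridian $r'$ and two
dividing curves of slope $s$. It is a standard neighborhood of a
Legendrian knot $L$, and we call it \emph{standard}. Replacing it by
any tight solid torus with the same boundary and meridian in $(r',s)$
is a negative contact surgery on $L$. Such a surgery is Legendrian
surgery on a link $L_1\cup\dots\cup L_k$, where $L_0=L$ and each
$L_{j+1}$ is a Legendrian push--off of $L_j$, stabilized some number
of times. With no stabilizations one gets contact
$(-1/k)$--surgery~\cite{H1, DG2}.

\item[(T3)] Let $B$ be a compact, connected, oriented surface with
nonempty boundary. A tight contact structure on $B\x S^1$ with convex
boundary and dividing curves of slope $\infty$ is isotopic to an
$S^1$--invariant one. The latter is determined up to isotopy by its
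multicurve in $B$. This multicurve has as many endpoints on each
boundary circle as there are dividing curves on the torus above it
\cite[\S4]{H2}; see also \cite[\S4]{Gi2}.
\end{enumerate}

\subsection*{Nonnegative twisting}

The next lemma is the usual normalization for this case; compare
\cite{H2, Gh}.

\begin{lem}\label{l:zero}
Let $\xi$ be a tight contact structure on $M$ with $t(\xi)\geq 0$.
Then $(M,\xi)$ is obtained from some $(Y_{g,n},\xi_\Ga)$ by negative
contact surgeries on fibers over $\Ga$, one for each singular fiber.
If there are no singular fibers, $\xi$ is isotopic to some $\xi_\Ga$.
\end{lem}

\begin{proof}
After stabilizing a Legendrian curve and isotoping $\xi$, we have a
Legendrian regular fiber of twisting zero. In its complement choose
disjoint fibered solid tori $U_1,\ldots,U_k$, $k\geq 1$, containing
all singular fibers. Take $k$ Legendrian push--offs of the given
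fiber; these are parallel fibers of twisting zero. Enlarge the $U_i$
disjointly until the $i$--th boundary contains the $i$--th push--off,
and make the boundaries convex while fixing these curves. The dividing
curves then have slope $\infty$. By~(T1) we obtain solid tori
$V_i\supset U_i$ with exactly two dividing curves of slope $\infty$.

By~(T3), $\xi$ is invariant on the complement $B\x S^1$ of the $V_i$,
after an isotopy. Close up its multicurve by one arc in each disk of
$\Si\setminus B$, and call the result $\Ga$. A fiber over a point of
$\Ga$ has, for $\xi_\Ga$, the invariant standard neighborhood
\[
\bigl(D^2\x S^1,\ \ker(x\,dz-dy)\bigr),
\]
whose multicurve is an arc. Hence filling $B\x S^1$ with standard
solid tori having \emph{any} integral meridians produces
$(Y_{g,n},\xi_\Ga)$ for some $n$.

Let $r_i$ be the meridional slope of $V_i$, and use the meridians
$\lfloor r_i\rfloor$. If $r_i$ is an integer, then $V_i$ is already
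standard. Otherwise $r_i\in(\lfloor r_i\rfloor,\infty)$, and $V_i$
arises by negative contact surgery, by~(T2).
\end{proof}

\begin{rem}\label{r:honda}
A standard neighborhood of a fiber of $(Y_{g,2g-2},\zeta)$ has
meridian $0$ and boundary slope $1$. Honda's structures on $Y_{g,n}$
are obtained by replacing it with a tight solid torus of meridian
$n-2g+2\geq 2$; see \cite[\S2]{LS1}. By~(T1) this solid torus contains
a convex torus of slope $\infty$, so Lemma~\ref{l:zero} applies. Now
$\xi_\Ga$ is universally tight if no region is a disk
\cite[Proposition~4.1]{Gi2}, whereas Honda's structures are virtually
overtwisted~\cite{H2}. So any multicurve representing one of them has
a disk region, and is not admissible.
\end{rem}

\begin{lem}\label{l:surgery}
Let $(M,\xi)$ be obtained from $(Y_{g,n},\xi_\Ga)$ by negative contact
surgeries on fibers $K_1,\ldots,K_l$ over distinct points of $\Ga$.
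Then $\xi$ is fillable if and only if $\Ga$ is admissible.
\end{lem}

\begin{proof}
If $\Ga$ is admissible, use Proposition~\ref{p:criterion}, (T2)
and~(F2).

Conversely, suppose that $\xi$ is fillable. Choose an open book for
$\xi_\Ga$ whose page is the ribbon of a Legendrian graph containing
the $K_i$, and let $\psi$ be its monodromy. By \cite[Lemma~3.3]{Et2},
a stabilization of either sign of a knot on a page is realized as
follows. One makes a new hole in the page near the boundary, adds the
right--handed Dehn twist around the hole to the monodromy, and slides
the knot across the hole from the appropriate side. This is a positive
stabilization of the open book, so the contact structure is unchanged.

Repeating this operation, and placing successive push--offs on
successive pages, we put the links of~(T2) on pages. Adding a
right--handed twist for each of their components gives an open book
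supporting $\xi$. Now cap off all the new holes. The twists around the
holes become trivial, and the $k_i$ curves which came from $K_i$ all
become isotopic to $K_i$. We are left with the original page and the
monodromy $\psi$ composed with $k_i$ right--handed twists along each
$K_i$.

By~(F4), the result of contact $(-1/k_i)$--surgeries on the $K_i$ is
therefore fillable. These surgeries replace standard solid tori with
boundary slope $\infty$ by others of the same kind, adding $k_i$ to
the integral meridional slope. As in the proof of Lemma~\ref{l:zero},
the result is $(Y_{g,n'},\xi_\Ga)$ for some $n'$. By
Proposition~\ref{p:criterion}, $\Ga$ is admissible.
\end{proof}

\subsection*{Negative twisting}

We use two results of Massot~\cite{Ma}. First, a contact structure
transverse to a Seifert fibration is fillable \cite[Theorem~A]{Ma}.
Second, a contact structure with $t(\xi)=-m<0$ can be isotoped to a
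\emph{normal form}. This means that there are disjoint fibered solid
tori $V_1,\ldots,V_k$, $k\geq 1$, containing the singular fibers, on
whose complement $B\x S^1$ the structure is pulled back from the unit
cotangent bundle $ST^*B$ by a fiberwise covering of degree $m$.

\begin{lem}\label{l:neg}
A tight contact structure $\xi$ on $M$ with $t(\xi)<0$ is fillable.
\end{lem}

\begin{proof}
Put $\xi$ in normal form, and let $V$ be one of the $V_i$, with
meridian $r$. Its boundary is convex and ruled by fibers, each of
which meets the dividing set $2m$ times. If there are $2d$ dividing
curves, their slope $s$ has denominator $m/d$. By~(T1) and the
definition of $t(\xi)$, no slope in $(r,s]$ has denominator less than
$m$. Hence $d=1$ and $s=x/m$ in lowest terms. Choose integers $a,p$
with
\[
xp-am=1,\qquad 0\leq p<m,
\]
and put $r'=a/p$. Then $r'\notin(r,s]$, that is, $r\in[r',s)$.

Replace each $V$ by the standard solid torus with meridian $r'$ and
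boundary slope $s$, and call the result $(M',\xi')$. By~(T2),
$(M,\xi)$ is obtained from $(M',\xi')$ by Legendrian surgeries. By~(F2)
it suffices to fill $\xi'$.

Suppose that $m\geq 2$, so that $p\geq 1$. The new solid torus has
meridian $\mu=p\mu_0-a\phi$ and contact longitude $\ell=x\phi-m\mu_0$.
Hence $\phi=m\mu+p\ell$. A model for it is the quotient of
\[
\bigl(D^2\x\R/\Z,\ \ker\re(e^{2\pi imz}dw)\bigr)
\quad\text{by}\quad
(w,z)\mapsto(e^{-2\pi im/p}w,\ z+1/p).
\]
Indeed, the quotient is tight, its dividing curves are the two
longitudes $e^{2\pi imz}w=\pm i$, and the Legendrian circles
$w=\text{const}$ on the boundary have class $m\mu+p\ell$. Near the
gluing torus, both sides are fiberwise coverings of degree $m$ of the
unit cotangent bundle of an annulus. Such a covering is determined by
the class of the dividing curves, so the gluing can be made to respect
the fibers. Thus $\xi'$ is tangent to a Seifert fibration of $M'$.
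Adding to a contact form a small one--form positive on the fibers
gives an isotopic, transverse contact structure. So $\xi'$ is
fillable.

Suppose now that $m=1$. Then $r'=\infty$, and $M'$ consists of $ST^*B$
and standard solid tori whose meridians are the fibers. Attach
cylindrical ends to $B$, with coordinate $u\geq 0$ and a product
metric, and let $v$ be the momentum dual to $u$. Let $\kappa(u)$ be an
unbounded function which extends smoothly by zero over $B$ and
satisfies $0<\kappa'<1$ for $u>0$. In the cotangent bundle consider
the domain and the Liouville form
\[
\{|\mathbf p|^2+\kappa(u)\leq 1\},\qquad
\mathbf p\,d\mathbf q-d(\kappa(u)v).
\]
The Liouville field
$\mathbf p\,\del_{\mathbf p}-\kappa'v\,\del_v+\kappa\,\del_u$ points
out of this compact domain. Over $B$ the contact boundary is $ST^*B$.
The rest consists of solid tori whose meridians are the fibers. They
are tight because the boundary is filled, and hence they are standard.
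So the domain is a filling of $(M',\xi')$.
\end{proof}

\subsection*{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Proposition~\ref{p:criterion} and~(F1) give the assertion about
$\xi_\Ga$. By Lemma~\ref{l:zero}, a tight structure which is not
isotopic to any $\xi_\Ga$ has negative twisting number, so it is
fillable by Lemma~\ref{l:neg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:seifert}]
Part~(a) is Lemma~\ref{l:neg}, and part~(b) combines
Lemmas~\ref{l:zero} and~\ref{l:surgery}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:conj}]
Let $(M,\xi)$ be the surgered manifold, which we may assume to be
tight. The $i$--th surgery solid torus $U_i$ has boundary slope $1$
and meridian $1/(1-r_i)$. For $i=1$ the meridian lies in $[2,\infty)$.
By~(T1), $U_1$ contains a solid torus $U_1'$ with two dividing curves
of slope $\infty$, and $U_1\setminus U_1'$ is a basic slice with
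slopes $\infty$ and $1$.

Both basic slices with these slopes occur in the standard solid torus
with meridian $2$ and boundary slope $1$: they are the complements of
standard neighborhoods of the two stabilizations of its core. Hence
\[
M\setminus(U_1'\cup U_2\cup\dots\cup U_k)
\]
is also the complement of $k$ fibered solid tori in Honda's tight
manifold $(Y_{g,2g},\xi_0)$. It contains a fiber of twisting zero,
near $\del U_1'$. The construction of $\Ga$ in Lemma~\ref{l:zero} can
be carried out entirely in this common complement. It therefore gives
the same multicurve for $\xi$ and for $\xi_0$. This multicurve is not
admissible by Remark~\ref{r:honda}, so $\xi$ is not fillable by
Lemma~\ref{l:surgery}.
\end{proof}

\begin{rem}
The hypothesis $g\geq 1$ cannot be dropped. No multicurve on the
sphere is admissible, yet the equator gives the fillable contact
structure on $S^1\x S^2$. For Seifert fibrations over the sphere the
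answer also depends on the surgery data; see~\cite{Mat} for the case
of three singular fibers. We have not treated such fibrations here.
\end{rem}

\end{document}
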